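\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb F}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\Qpbar}{\overline{\mathbb Q}_p}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\m}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\diag}{\mathrm{diag}}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

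\begin{document}
\title{Weights in Serre's conjecture over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an imaginary CM field and $p$ a prime, which may decompose in $F$ in any way. We prove that if an irreducible, decomposed generic representation $\rho:G_F\to\GL_n(\Fpbar)$ occurs in the cohomology of $\GL_n/F$ with coefficients in a Serre weight, then at each place above $p$ it has a crystalline lift of the corresponding Hodge type. For $n=2$ this carries Schein's theorem on Hilbert modular forms over to torsion classes, with no bound on the weight or the ramification. For $n=2$ and $p$ odd we also prove the converse, under a Taylor--Wiles hypothesis, in two cases: when the cohomology lies in the expected degrees, and, under a condition on the primes above $p$, when $\rho$ comes from a suitable cusp form of weight two.
\end{abstract}
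\maketitle

\section{Introduction}
Let $F$ be an imaginary CM field, $F^+$ its maximal totally real subfield, $g=[F^+:\Q]$, and $p$ any prime. For a finite place $v$ of $F$ we denote by $k_v$ the residue field and by $I_v\subset G_v\subset G_F$ inertia and decomposition groups. We study the weights in which a mod $p$ representation of $G_F$ can occur in the cohomology of $\GL_n/F$, for $n\ge2$.

\begin{definition}
A \emph{(Serre) weight} is a tensor product $\sigma=\bigotimes_{v|p}\sigma_v$ of irreducible $\Fpbar$-representations $\sigma_v$ of the groups $\GL_n(k_v)$.
\end{definition}

When $n=2$ the factors have the form
\begin{equation}\label{wt}
\sigma_v=\bigotimes_{\tau:k_v\hookrightarrow\Fpbar}(\det\nolimits^{w_\tau}\mathrm{Sym}^{k_\tau-2}k_v^2)\otimes_{k_v,\tau}\Fpbar,\qquad 2\le k_\tau\le p+1 .
\end{equation}
An irreducible $\rho:G_F\to\GL_n(\Fpbar)$ has a set $W(\rho)$ of modular weights, and a set $W^?(\rho)$ of predicted weights, which depends only on the restrictions $\rho|_{G_v}$ for $v|p$.

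For $n=2$ and a totally real base field, Schein \cite{Schein} extended the prediction of Buzzard, Diamond and Jarvis \cite{BDJ} to places with ramification index $e>1$. His main theorem says that modular weights are predicted at $v$, provided that $\rho|_{G_v}$ is irreducible, $e<p-1$, and $k_\tau-2+e\le p-1$ for all $\tau$. These restrictions were removed by Gee, Liu and Savitt \cite{GLS} for odd $p$, and Wang \cite{Wang} extended their local theorem to $p=2$. The converse is known for odd $p$ under a Taylor--Wiles hypothesis \cite{GK,GLS}. All of this work begins by lifting a mod $p$ eigenform to characteristic zero.

Over a CM field the eigenclasses are typically torsion, and this first step fails. Torrey \cite{Torrey} has given numerical evidence for the recipe of \cite{BDJ} over imaginary quadratic fields. The closest theorem we know is the local--global compatibility result of Caraiani and Newton \cite[Thm.~1.3]{CN}, which builds on \cite{ACC} and was extended by Hevesi \cite{Hev}. It requires that $p$ split in an imaginary quadratic subfield of $F$ and that $F^+$ have at least three primes above $p$. For cusp forms such conditions are removed by solvable base change \cite{CN,AHTW}, but the trace formula does not provide this for torsion classes.

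The next section recalls the conjecture. In the third section we prove our main result, Theorem \ref{main}:
$$W(\rho)\subset W^?(\rho)\quad\text{for all $F$, $p$, $n$ and all irreducible generic $\rho$.}$$
Genericity is the usual condition of Caraiani and Scholze at one auxiliary prime, and is not a condition at $p$. For $n=2$ the theorem gives Schein's formula, with no restriction on the $k_\tau$ or on $e$. In the fourth section we prove Theorem \ref{converse}, which gives the equality $W(\rho)=W^?(\rho)$ for $n=2$ under further hypotheses, for fields of any degree. The last section contains examples, and shows that genericity is automatic when $n=2$ and $F$ is imaginary quadratic.

We borrow several ideas. Base change of degree $p$ by Smith theory is due to Treumann and Venkatesh \cite{TV}; we need it with nontrivial coefficients. Proposition \ref{lgc} follows the strategy of \cite{CN}, namely $P$-ordinary parts at one place and, on Scholze's suggestion, deep level at the others. Our version covers nonsplit places and Serre weights and needs no induction on the degree. Away from $p$ it should be compared with \cite{Hev2}. The use of cycles comes from \cite{GK,EG}, and the use of Euler characteristics of patched complexes from \cite{CG,ACC}. Lemma \ref{herbrand} is a variant of Thomason's localization theorem \cite{Th}. Proposition \ref{conn} is in the spirit of the connectedness theorems for Kisin varieties of Kisin, Gee, Imai and Hellmann (see \cite{Hel}), but it treats all tame types at once.

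\section{A conjecture over CM fields}
Let $\OO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$. We assume that $k$ contains the eigenvalues of all elements in the image of $\rho$. Fix an isomorphism $\Qpbar\simeq\mathbb C$. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$.

A \emph{level} is a neat open subgroup $K=\prod K_w$ of $\GL_n(\widehat{\OO}_F)$. Put $\mathbb X=\GL_n(F\otimes\R)/K_\infty\R_{>0}$ and
$$Y_K=\GL_n(F)\backslash(\mathbb X\times\GL_n(\A_F^\infty))/K .$$
This is an oriented manifold of dimension $d-1$, where $d=n^2g$. Let $S$ consist of all places above a finite set of primes which contains $p$ and the primes where $F$, $K$ or $\rho$ is ramified. A representation of $\prod_{w\in S}K_w$ defines a local system on $Y_K$, and the Hecke algebra $\T=\OO[T_{w,i}:w\notin S,\,1\le i\le n]$ acts on its cohomology. Let $\m\subset\T$ be the maximal ideal modulo which $\sum_i(-1)^i(\#k_w)^{i(i-1)/2}T_{w,i}X^{n-i}$ is the characteristic polynomial of arithmetic Frobenius at $w$ on $\rho$.

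\begin{definition}
We say that $\rho$ is \emph{modular of weight $\sigma$}, and write $\sigma\in W(\rho)$, if $H^*(Y_K,\sigma)_\m\neq0$ for some level $K$ which is maximal at $p$. We say that $\rho$ is \emph{generic} if there is a prime $\ell\ne p$, split completely in $F$, such that at each $w|\ell$ it is unramified and its Frobenius eigenvalues satisfy $\alpha_i/\alpha_j\ne\ell$ for $i\ne j$.
\end{definition}

There are then infinitely many such $\ell$, so we may take $\ell$ outside $S$. By the Hochschild--Serre spectral sequence, modularity persists when $K$ is replaced by a normal open subgroup away from $p$.

Let $H$ be the localization at $\m$ of the cohomology of a finite local system, and let $\T(H)$ be the image of $\T$ in $\mathrm{End}(H)$. By \cite[Thm.~V.4.1]{Scholze} (see also \cite{NT}) there are an ideal $J$, nilpotent of order bounded in terms of $n$ and $g$, and a lift
\begin{equation}\label{rhoH}
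\rho_H:G_{F,S}\longrightarrow\GL_n(\T(H)/J)
\end{equation}
of $\rho$ with the above Frobenius polynomials. The central ideles act on $H$ through a ray class group. Modulo $J$ they therefore act by the character corresponding to $\varepsilon^{-n(n-1)/2}\det\rho_H$.

Let $\lambda=(\lambda_\kappa)$ be a family of dominant weights of $\GL_n$, indexed by the embeddings $\kappa:F_v\hookrightarrow\Qpbar$. A de Rham representation of $G_v$ has \emph{Hodge type} $\lambda$ if its $\kappa$-Hodge--Tate weights are the $\lambda_{\kappa,i}+n-i$. Write $V_\lambda$ for the tensor product of the corresponding dual Weyl modules over $\OO$. A weight $\sigma_v$ is a tensor product over $\tau:k_v\hookrightarrow\Fpbar$ of simple modules with $p$-restricted highest weights $a_\tau$. We say that $\lambda$ \emph{lifts} $\sigma_v$ if $\lambda_\kappa=a_\tau$ for one $\kappa$ above each $\tau$, and $\lambda_\kappa=0$ for the others. Then $\sigma_v\subset V_\lambda/\varpi$, with equality if $n=2$.

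Let $W^?_v(\rho)$ be the set of $\sigma_v$ such that $\rho|_{G_v}$ has a crystalline lift whose Hodge type lifts $\sigma_v$ (compare \cite{GHS}). Let $W^?(\rho)$ be the set of $\sigma$ with $\sigma_v\in W_v^?(\rho)$ for all $v|p$.

\begin{conjecture}\label{conj}
If $n=2$ and $\rho$ is irreducible and modular, then $W(\rho)=W^?(\rho)$.
\end{conjecture}

For $n=2$ and $\rho|_{G_v}$ semisimple, $W^?_v(\rho)$ is the set defined by Schein, by \cite[Thm.~4.1.6]{GLS} and \cite[Thm.~5.4]{Wang}. In particular, suppose that $\rho|_{G_v}$ is irreducible, and let $e$ be the ramification index of $v$. Then the weight (\ref{wt}) lies in $W_v^?(\rho)$ if and only if there are labelings $\{\tilde\tau,\tilde\tau'\}$ of the extensions of each $\tau$ to the quadratic extension of $k_v$, and integers $0\le\delta_\tau\le e-1$, such that
\begin{equation}\label{schein}
\rho|_{I_v}\simeq\phi\oplus\phi^{\#k_v},\qquad
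\phi=\prod_\tau(\psi_{\tilde\tau}\psi_{\tilde\tau'})^{w_\tau}\,\psi_{\tilde\tau}^{k_\tau-1+\delta_\tau}\psi_{\tilde\tau'}^{e-1-\delta_\tau}.
\end{equation}
Here the $\psi_{\tilde\tau}$ are the fundamental characters.

\section{A theorem in one direction}
We first prove local--global compatibility under the condition
\begin{equation}\tag{D}
[F^+_{\bar v}:\Q_p]\le g/2\quad\text{for every place $\bar v|p$ of $F^+$,}
\end{equation}
and then arrange (D) by base change.

\subsection{Local--global compatibility}
A \emph{datum} at $w\in S$ consists of $K_w$, a finite free $\OO$-module $L_w$ with a smooth action of $K_w$, and, if $w|p$, a Hodge type $\lambda_w$. Put $W_w=L_w\otimes V_{\lambda_w}$ if $w|p$, and $W_w=L_w$ otherwise. Here we allow Weyl modules as well as their duals. When $n=2$ a datum may include \emph{extra operators} of one of two kinds.
\begin{enumerate}
\item For $w|p$, $K_w$ maximal and $L_w=\OO$: the operator
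$$T_w=\prod\nolimits_\kappa\kappa(\varpi_w)^{-\lambda_{\kappa,2}}\,[K_w\,\diag(\varpi_w,1)K_w],$$
where $\varpi_w$ is a fixed uniformizer of $F_w$.
\item For $w\nmid p$, $K_w$ the Iwahori subgroup and $L_w=\OO[\Delta_w]$, where $\Delta_w$ is a $p$-group quotient of the diagonal torus of $\GL_2(k_w)$: the elements of $\Delta_w$.
\end{enumerate}
These are adjoined to $\T$, and $\m$ is replaced by a maximal ideal above it.

Write $\rec^T(\pi)=\rec(\pi\otimes|\det|^{(1-n)/2})$. A \emph{point of the datum} is a characteristic zero lift $\rho_w$ of $\rho|_{G_w}$, together with values of the extra operators, with two properties. First, $\rho_w$ is de Rham of Hodge type $\lambda_w$ if $w|p$. Second, $\mathrm{WD}(\rho_w^\vee)^{F\text{-ss}}=\rec^T(\pi)$ for an essentially tempered $\pi$ such that $(\pi\otimes L_w)^{K_w}$ contains a nonzero eigenvector with the given eigenvalues. Adjoin the extra operators to the framed deformation ring $R_w^\square$ and complete. Let $R_w$ be the quotient defined by the Zariski closure of these points. If $K_w$ is maximal and $L_w=\OO$, then all the points are crystalline (for $w|p$) or unramified (for $w\nmid p$).

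\begin{proposition}\label{lgc}
Assume {\rm(D)}, and let $\rho$ be irreducible and generic. Given data at all $w\in S$, put $W=\bigotimes W_w$. Let $\cW$ be either $W/\varpi^m$, or a weight $\sigma\subset W/\varpi$ when $W=\bigotimes_{v|p}V_{\lambda_v}$ with $\lambda_v$ lifting $\sigma_v$. Let $H=H^*(Y_K,\cW)_\m$. Then the ideal $J$ in {\rm(\ref{rhoH})} can be enlarged so that $\rho_H|_{G_w}$ and the extra operators define a map $R_w\to\T(H)/J$ for every $w\in S$, while $J^c=0$ for a constant $c=c(n,g,\#S)$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Reductions.} It suffices to treat one degree $H=H^q$ and the places $w$ above one place $\bar v$ of $F^+$, with a bound depending only on $n$ and $g$. Let $l$ be the residue characteristic of $\bar v$. We may enlarge $\OO$, and also $S$, since almost all Hecke operators determine $\rho_H$. The assertion passes to subquotients and direct sums, and to extensions at the cost of increasing $c$. By Hochschild--Serre we may therefore assume that the coefficients come from $\bar v$ alone, and that at the other places of $S$ the level is the principal congruence subgroup modulo a large power of the residue characteristic.

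Put $d_0=n^2[F^+_{\bar v}:\Q_p]$ if $l=p$, and $d_0=0$ otherwise. Cohomology with and without compact supports agree at $\m$ \cite[Thm.~4.2]{NT}. So Poincar\'e duality lets us replace $q$ by $d-1-q$ and the data by their duals. As $2d_0\le d$, we may assume that
$$d_0\le q\le d-1.$$

We may also twist by characters of $G_F$, shrinking the level again. If $l=p$, a twist by a power of $\varepsilon$ makes $\lambda_{\kappa,1}\le-1$ for all $\kappa$ above $\bar v$. Next, let $k_0$ be the current residue field, and let $\xi$ be a root of unity of prime order greater than $4ng$ and prime to $p\cdot\#k_0^\times$. By Grunwald--Wang there is a character of the same order which is unramified at the places above $\bar v$ and $\ell$, with value $\xi$ on geometric Frobenius there. Twist $\rho^\vee$ by it, and put
$$r=\rho^\vee,\qquad r'=r^{c,\vee}\otimes\varepsilon^{1-2n},$$
where the superscript $c$ denotes complex conjugation. At these places the constituents of $r$ are twists by $\mathrm{ur}(\xi)$ of representations with eigenvalues in $k_0$, and those of $r'$ are such twists by $\mathrm{ur}(\xi^{-1})$. In particular $r\oplus r'$ is generic at $\ell$.

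\textbf{Step 2. The unitary group.} Let $\tilde G/F^+$ be the quasi-split group $U(n,n)$, with Siegel parabolic $P=MN$ and opposite radical $\bar N$. The lower right block identifies $M$ with $\mathrm{Res}_{F/F^+}\GL_n$. Choose $j\ge1$ such that the congruence subgroup modulo $l^j$ lies in $K_{\bar v}=\prod_{w|\bar v}K_w$ and acts trivially on $L=\bigotimes_{w|\bar v}L_w$. Let $\cP\subset\tilde G(F^+_{\bar v})$ be the group of integral matrices whose upper right block vanishes modulo $l^j$ and whose lower right block lies in $K_{\bar v}$. It acts on $L$ and has an Iwahori factorization $\bar N_0K_{\bar v}N_1$. Let $\tilde K$ be $\cP$ at $\bar v$, the principal congruence subgroup matching $K$ at the other places of $S$, and hyperspecial elsewhere. Let $X$ be the locally symmetric space of level $\tilde K$, of dimension $2d$. Let $\partial X$ be its Borel--Serre boundary and $X^P\subset\partial X$ the stratum of $P$.

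If $l=p$, the weights
$$\tilde\lambda_\kappa=(-\lambda_{\kappa c,n},\dots,-\lambda_{\kappa c,1},\lambda_{\kappa,1},\dots,\lambda_{\kappa,n})$$
at $\bar v$ are dominant, with a gap of at least $2$ in the middle. We take $\tilde\lambda=0$ at all other places above $p$. Let $\tilde V$ be the algebraic lattice generated by $V_\lambda$ in the representation of highest weight $\tilde\lambda$. Decomposing $\tilde W=L\otimes\tilde V$ under the centre of $M$ gives $\tilde W=W\oplus W^-$, where $N_1$ acts trivially on $W$. Put $\tilde\cW=\cW\oplus W^-/\varpi^m$, with $m=1$ if $\cW=\sigma$. This is a $\cP$-stable submodule of $\tilde W/\varpi^m$.

Call $b\in M(F^+_{\bar v})$ \emph{contracting} if $b\bar N_0b^{-1}\subset\bar N_0$ and $b^{-1}N_1b\subset N_1$. The central element $z=\diag(l^{-1},l)$ is contracting. Rescale its action on $\tilde W$ to be the identity on $W$, and let $U=[\cP z\cP]$. An extra operator $T_w$ acts on the $U$-invertible part of cohomology as $[\cP\,\diag(\varpi_w,1)z^i\cP]\,U^{-i}$ for large $i$, with the same rescalings. Let $\tilde\T$ be generated by the unramified Hecke algebra of $\tilde G$, by $U^{\pm1}$ and by the extra operators. It acts on $H$ through the unnormalized Satake transform, with $U$ acting as the central idele $l_{\bar v}$. We localize everything at the resulting maximal ideal, which corresponds to $r\oplus r'$. We use the following facts.

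\begin{itemize}
\item[(U1)] For any finite local system coming from $S$, and any level at $S$, we have $H^i(X)=0$ for $i<d$ and $H^i_c(X)=0$ for $i>d$. For constant coefficients this is \cite{CS}, in the form of \cite[Thm.~1.3]{Ko}. The general case follows by Hochschild--Serre and duality.
\item[(U2)] The restriction $H^*(\partial X)\to H^*(X^P)$ is an isomorphism, since the other strata give Galois representations with at least three constituents \cite[Thm.~2.4.2]{ACC}.
\item[(U3)] Each characteristic zero eigensystem $x$ in interior cohomology comes from a discrete automorphic representation $\tilde\pi$, and has a semisimple Galois representation $\tilde r_x$ of dimension $2n$. Genericity at $\ell$ forces the Arthur $\mathrm{SL}_2$ to be trivial. Hence $\tilde\pi_{\bar v}$ is tempered, $\tilde r_x^\vee$ has Hodge type $\tilde\lambda$, and $\mathrm{WD}(\tilde r_x|_{G_w})$ is pure \cite{Mok,Ca}. If $\tilde\pi_{\bar v}$ has the cuspidal support of the unnormalized induction of $\bigotimes_{w|\bar v}\pi_w$ from $P$, then the semisimplification of $\mathrm{WD}(\tilde r_x|_{G_w})$ is that of $\rec^T(\pi_w)\oplus\rec^T(\pi_{w^c})^{c,\vee}(1-2n)$ \cite{Mok,Moe}.
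\end{itemize}
(For general $F$, the results (\ref{rhoH}) and (U2) also rely on \cite{Mok}. The results assumed in that memoir are supplied by \cite{AGI,HD}.)

\textbf{Step 3. Moving to the middle degree.} We claim that $H$ is a $\tilde\T$-subquotient of the interior cohomology $\tilde H=H^d_!(X',\tilde W)$ of a cover $X'\to X$ with the same level at $\bar v$. The module $\tilde H$ is torsion-free by (U1).

Let $X_0\subset X^P$ be the open and closed subset represented by $P(\A^\infty_{F^+})$. The projection $\mathrm{pr}:X_0\to Y_K$ is a bundle of $d$-dimensional tori. Let $N'\simeq\Z_p^{d-d_0}$ be the product of the groups $\tilde K_{\bar w}\cap N$ over the places $\bar w|p$ other than $\bar v$. Since $K$ acts trivially on $N'/p^m$, a basis of $\mathrm{Hom}(N',\OO/\varpi^m)$ gives $d-d_0$ classes in $H^1(X_0,\OO/\varpi^m)$. These are invariant under the Hecke correspondences at all remaining places. Let $\omega$ be the product of $d-q$ of them; note that $1\le d-q\le d-d_0$. Define
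$$\iota:H\longrightarrow H^d(X^P,\tilde\cW),\qquad \alpha\longmapsto\mathrm{pr}^*\alpha\cup\omega\ \text{ extended by zero.}$$

The map $\iota$ is injective. To see this, pull back to the covers of $X_0$ obtained by replacing $N_1$ by $l^iN_1$. For large $i$ the projection $\tilde\cW\to\cW$ is a map of local systems. In the limit over $i$ the cohomology of a fibre is the exterior algebra on our $d-d_0$ classes, so the Leray--Hirsch theorem applies.

The map $\iota$ is also $\tilde\T$-linear. Away from $S$ this follows from the Iwasawa decomposition. At $\bar v$, let $b$ be contracting and write $K_{\bar v}bK_{\bar v}=\bigsqcup h_ibK_{\bar v}$. Then $\cP b\cP=\bigsqcup h_i\bar nb\cP$, with $\bar n\in\bar N_0/b\bar N_0b^{-1}$. The operator $[\cP b\cP]$ preserves cochains supported on $P\cP=P\bar N_0$, because $P\bar N_0b^{-1}\subset P\bar N_0$. At a point of $P$ only the terms with $\bar n=1$ survive, and these give $[K_{\bar v}bK_{\bar v}]$.

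By (U1) and (U2), $H^d(X,\tilde\cW)$ surjects onto $H^d(X^P,\tilde\cW)$. Let $H_1$ be the preimage of $\iota(H)$. Define $X'$ by a deeper principal level at the places $\bar w|p$ other than $\bar v$, so that $N'$ is replaced by $p^mN'$. Then $\omega$ dies on the preimage of $X_0$. The maps
$$H^d(X,\tilde\cW)\longrightarrow H^d(X',\tilde\cW)\longrightarrow H^d(X',\tilde W/\varpi^m)$$
are injective, as there is no cohomology below degree $d$. The image of $H_1$ vanishes on $\partial X'$, so it comes from $H^d_c(X',\tilde W/\varpi^m)$. This group is a quotient of $H^d_c(X',\tilde W)$ by (U1). The claim follows.

\textbf{Step 4. The points of $\tilde H$.} Let $x$ and $\tilde\pi$ be as in (U3), with $x$ occurring in $\tilde H$. By Jacquet's lemma, the $U$-invertible part of $(\tilde\pi_{\bar v}\otimes L)^{\cP}$ is $((\tilde\pi_{\bar v})_{\bar N}\otimes\delta_P\otimes L)^{K_{\bar v}}$, compatibly with contracting operators. So $x$ occurs in $(\pi\otimes L)^{K_{\bar v}}$ for an irreducible subquotient $\pi=\bigotimes\pi_w$ of $(\tilde\pi_{\bar v})_{\bar N}\otimes\delta_P$, and (U3) applies to $\pi$. We show that $\tilde r_x|_{G_w}$ has an $n$-dimensional subrepresentation $r_{x,w}$ whose reduction has the same constituents as $r|_{G_w}$, and whose dual satisfies the two conditions of the datum.

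Suppose that $l=p$. The eigenvalue of $U$ is a unit, and it equals
$$p^{-\sum_{\kappa,i}\lambda_{\kappa,i}}\prod\nolimits_w\omega_{\pi_w}(p).$$
Thus the sum of the Newton slopes of $\rec^T(\pi_w)$ equals the sum of the $n$ smallest Hodge slopes of $D_{\mathrm{pst}}(\tilde r_x|_{G_w})$, after adding over $w|\bar v$. The Newton polygon lies above the Hodge polygon, so equality holds for each $w$, and the two polygons touch at abscissa $n$. By the gap in $\tilde\lambda$, the remaining Newton slopes exceed those of $\rec^T(\pi_w)$ by more than $1$. So monodromy preserves both halves of the slope decomposition. The lower half is weakly admissible, with the $n$ smallest filtration jumps at every embedding. It defines $r_{x,w}$, and $r_{x,w}^\vee$ has Hodge type $\lambda_w$. If $l\ne p$, let $r_{x,w}$ denote for the moment the sum of the constituents of $\tilde r_x|_{G_w}$ that make up $\rec^T(\pi_w)$.

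In either case $\prod_w\det r_{x,w}(\mathrm{Art}_w(l))$ is the eigenvalue of $U$, up to a factor in $\Z_p^\times$. Its reduction therefore lies in $\xi^{\sum_w e_wn}k_0^\times$, where $e_w$ is the ramification index of $w$. Suppose that a part of dimension $n_w$ of the reduction of $r_{x,w}$ comes from $r$, and the rest from $r'$. Then the same reduction lies in $\xi^{\sum_w e_w(2n_w-n)}k_0^\times$. By the choice of $\xi$ we get $n_w=n$. If $l\neq p$, it follows that monodromy cannot connect $r_{x,w}$ to the other constituents, so $r_{x,w}$ underlies a direct summand.

Now $\mathrm{WD}(r_{x,w})$ is a direct summand of a pure representation, so it is pure of the same weight. Hence $\pi\otimes\delta_P^{-1/2}$ has unitary central character. It is a constituent of the normalized Jacquet module of a tempered representation, so it is tempered \cite[III.3]{Wal}. Pure Frobenius-semisimple representations are determined by their semisimplifications \cite[Lemma 1.4]{TY}. Therefore $\mathrm{WD}(r_{x,w})^{F\text{-ss}}=\rec^T(\pi_w)$.

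\textbf{Step 5. Conclusion.} Let $\tilde A$ be the reduced quotient of the image of $\tilde\T$ in $\mathrm{End}(\tilde H)$. The Jacquet modules above have length at most $(2n)!$, so the nilradical is nilpotent of bounded order. After enlarging $J$ we get a map $\tilde A\to A=\T(H)/J$. Let $r_A=\rho_H^\vee$, and define $r'_A$ as in Step 1.

Let $B$ be the image of $\tilde A[G_F]$ under $\prod_x\tilde r_x$. An element $b$ of the kernel satisfies $\mathrm{tr}\,(r_A\oplus r'_A)(b\gamma)=0$ for all $\gamma\in G_F$. As $A[G_F]$ surjects onto $M_n(A)\times M_n(A)$, we get $r_A(b)=0$. So $r_A$ factors through $B$.

Take a geometric Frobenius lift $\gamma\in G_w$. By Hensel's lemma there is an idempotent $\mathbf e\in\tilde A[\gamma]\subset B$ that cuts out the eigenvalues reducing into $\xi k_0^\times$. The algebra $B$ is Cayley--Hamilton and residually multiplicity free, so $\mathbf eB\mathbf e\simeq M_n(\tilde A)$ \cite[Thm.~2.22]{Ch}. In $\tilde r_x$ the image of $\mathbf e$ is $r_{x,w}$. Hence $h\mapsto\mathbf eh\mathbf e$ is a representation $G_w\to\GL_n(\tilde A)$ which specializes to each $r_{x,w}$. Since $r_A(\mathbf e)=1$, its pushforward to $A$ is conjugate to $r_A|_{G_w}$. As $\tilde A$ is reduced and $\OO$-flat, its dual defines the required map $R_w\to\tilde A\to A$.
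\end{proof}

\subsection{Base change of degree $p$}
We drop (D). Choose a large prime $\ell_0\equiv1\pmod{2p}$ modulo which $\ell$ and all primes below $S$ are $p$th powers. Let $F'$ be the compositum of $F$ with the subfield of degree $p$ of $\Q(\zeta_{\ell_0})$, and put $C=\mathrm{Gal}(F'/F)$. Then $F'$ is CM, and all places in $S$ or above $\ell$ split in $F'/F$. So $F'$ satisfies (D). Since $F'/F$ is totally ramified at $\ell_0$, the restriction $\rho|_{G_{F'}}$ is irreducible, and it is generic.

Let $K'$ be $K_w$ at the places above $w\in S$, the first principal congruence subgroup at the places above $\ell_0$, and maximal elsewhere. Replace $K$ by its normal subgroup $K'^C$, and add $\ell_0$ to $S$. Write $Y=Y_K$, and $Y'$ for the space of level $K'$ over $F'$.

Keep in $\T$ only the operators at places split in $F'$. Then $\T^{\otimes p}$ acts on the cohomology of $Y'$. Put $\nu(t)=t^{\otimes p}$. Inverting all $\nu(t)$ with $t\notin\m$ is localization at the maximal ideal of $\rho|_{G_{F'}}$. The omitted operators do not affect the localizations. Indeed, the remaining places have density one in $F'$, and $\rho$ is the only extension of $\rho|_{G_{F'}}$ to $G_F$.

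Let $\Lambda=\OO/\varpi^m$, and let $V$ be a finite free $\Lambda$-module on which $K$ acts through places split in $F'$. It gives a $C$-equivariant local system $V^{\boxtimes p}$ on $Y'$. Let $\mathrm{Fr}:\Lambda\to\Lambda/p$ be the $p$th power map.

\begin{lemma}\label{smith}
There is a spectral sequence of $(\T^{\otimes p})^C$-modules converging to the equivariant cohomology $H^*_C(Y',V^{\boxtimes p})$, with $E_2^{a,0}=0$ for $a>\dim Y'$ and
$$E_2^{a,b}=H^a(Y,V\otimes_{\Lambda,\mathrm{Fr}}H^b(C,\Lambda))\quad\text{for }b>0.$$
On these last terms $\nu(t)$ acts as $t$, and traces from $\T^{\otimes p}$ act as zero. If $\Lambda=k$, the spectral sequence degenerates in large total degree.
\end{lemma}

\begin{proof}
We have $H^1(C,K')=1$. This follows from Shapiro's lemma at split places, from Hilbert's Theorem 90 at inert places, and at $\ell_0$ because the group there is pro-$\ell_0$. Also $H^1(C,\GL_n(F'))=1$. The group $\GL_n(F')\times K'$ acts freely on $\mathbb X'\times\GL_n(\A^\infty_{F'})$, whose fixed locus under $C$ is $\mathbb X\times\GL_n(\A_F^\infty)$. Hence $Y'^C=Y$.

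View singular cochains on $Y'$ as $K'$-invariant cochains on the space $\GL_n(F')\backslash(\mathbb X'\times\GL_n(\A^\infty_{F'}))$, with the adelic group made discrete. Hecke operators then act on cochains by sums over cosets. Take the spectral sequence whose term $E_1^{a,b}$ is $H^b(C,-)$ of the $a$-cochains. For $b>0$ only simplices in $Y$ contribute, since $C$ permutes the others freely. Choosing a basis of $V$ shows that $x\otimes\beta\mapsto x^{\otimes p}\cup\beta$ is an isomorphism
$$V\otimes_{\Lambda,\mathrm{Fr}}H^b(C,\Lambda)\simeq H^b(C,V^{\otimes p}).$$
This gives the terms with $b>0$. The row $b=0$ can be computed from an equivariant triangulation, so it vanishes above $\dim Y'$.

If $t=\sum_ih_i$ is a sum over cosets, then $\nu(t)$ is the sum of all tuples $(h_{i_1},\dots,h_{i_p})$. Apply it to an invariant cochain and evaluate on a fixed simplex. The nonconstant tuples contribute a trace, and the constant tuples give $t$. Traces act as zero on the cohomology of $C$ in positive degree.

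Finally let $\Lambda=k$. In large total degree, restriction identifies our spectral sequence with that of $H^*_C(Y,V^{\otimes p})$. A class $\alpha\in H^a(Y,V)$ has a Steenrod power in $H_C^{pa}(Y,V^{\otimes p})$, natural for maps of pairs \cite[Ch.~VII]{SE}. This power vanishes on the $(a-1)$-skeleton of $Y$. Its leading term can be computed on each $a$-cell relative to its boundary, where $V$ is constant. The result is $\alpha\otimes\beta_a$ with $0\ne\beta_a\in H^{(p-1)a}(C,k)$, because the Steenrod operation of degree zero is the identity. So $\alpha\otimes\beta_a$ is a permanent cycle. Multiplying by $H^*(C,k)$ shows the same for every class in large degree.
\end{proof}

\begin{theorem}\label{main}
Let $F$ be any imaginary CM field and $p$ any prime. Let $\rho:G_F\to\GL_n(\Fpbar)$ be irreducible, generic, and modular of weight $\sigma$. Then for every $v|p$ and every $\lambda$ lifting $\sigma_v$, the representation $\rho|_{G_v}$ has a crystalline lift of Hodge type $\lambda$. Thus $W(\rho)\subset W^?(\rho)$. In particular, if $n=2$ and $\rho|_{G_v}$ is irreducible, then $\rho|_{I_v}$ has the form {\rm(\ref{schein})}.
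\end{theorem}

\begin{proof}
By Lemma \ref{smith} with $V=\sigma$, the localization of $H^*_C(Y',\sigma^{\boxtimes p})$ is nonzero. The spectral sequence
\begin{equation}\label{ss2}
H^a(C,H^b(Y',V^{\boxtimes p}))\Longrightarrow H_C^{a+b}(Y',V^{\boxtimes p})
\end{equation}
shows that $\rho|_{G_{F'}}$ is modular of weight $\sigma^{\boxtimes p}$. Apply Proposition \ref{lgc} over $F'$. For $w|v$ the ring $R_w$ is nonzero, so its datum has a point. As $F'_w=F_v$, this point is the required lift.
\end{proof}

\section{A theorem in the other direction}
In this section $n=2$ and $p$ is odd.

\subsection{Local deformation rings}
Fix $v|p$, with ramification index $e$ and $\#k_v=q=p^s$, and put $\rho_v=\rho|_{G_v}$. We use the following reduced $\OO$-flat rings.
\begin{itemize}
\item $R^\lambda$ parametrizes crystalline lifts of a Hodge type $\lambda$ that lifts a weight.
\item $R^{\lambda,\bar a}$ is a localization of the finite $R^\lambda$-algebra $R^\lambda[T_v]\subset R^\lambda[1/p]$, at the residual value $\bar a\in k$ of the normalized trace of Frobenius $T_v$.
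\item $R^\tau$ parametrizes potentially Barsotti--Tate lifts of tame type $\tau$. The corresponding representation of $\GL_2(k_v)$ is $\sigma(\tau)$.
\item $R^{\mathrm{ss},\theta}$ parametrizes potentially semistable lifts of Hodge type $0$ and scalar tame type $\theta\oplus\theta$. It corresponds to $\theta\otimes\St$, where we also write $\theta$ for $\theta\circ\det$.
\end{itemize}
Every lift is uniquely the twist of a \emph{normalized} lift, one with Teichm\"uller determinant, by a residually trivial character $\mu$. Each ring above is a power series ring in one variable, the unramified twist, over a ring of normalized lifts. On $R^{\lambda,\bar a}$ we use the twist-invariant coordinate $T^0=T_v/\mu(\gamma_v)$, where $\gamma_v$ is an arithmetic Frobenius lift corresponding to $\varpi_v$. We take $\OO$ so large that all components of these rings and of their special fibres are geometrically irreducible.

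The next two facts come from \cite[Thms.~1.2, 1.3 and \S1]{CEGS3} and \cite[\S8.6]{EG}, on passing to versal rings. Those references apply to $\rho_v(-1)$.
\begin{itemize}
\item[(L1)] Each non-Steinberg weight $\sigma_v$ has a finite set of \emph{branches}, which are integral closed subschemes of $\Spec R_v^\square/\varpi$. This set is nonempty exactly when $\sigma_v\in W_v^?(\rho)$, and it contains the components of $R^\lambda/\varpi$ for $\lambda$ lifting $\sigma_v$. Distinct weights have no common branch. The cycle of $R^\tau/\varpi$ is the sum, with multiplicity one, of the branches of the constituents of $\overline{\sigma(\tau)}$. Every non-Steinberg weight is such a constituent for some $\tau$.
\item[(L2)] The ring $R^{\mathrm{ss},\theta}/\varpi$ is generically reduced, and it is nonzero exactly when $\theta\otimes\St\in W_v^?(\rho)$. A tr\`es ramifi\'ee $\rho_v$ has only one predicted weight.
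\end{itemize}
A point of $R^{\mathrm{ss},\theta}$ with nonzero monodromy is a twist of an extension of $1$ by $\varepsilon$, and peu ramifi\'ee extensions have Barsotti--Tate lifts. So if $\rho_v$ is not tr\`es ramifi\'ee, then
\begin{equation}\label{sttriv}
\theta\otimes\St\in W_v^?(\rho)\ \Longrightarrow\ \theta\in W_v^?(\rho).
\end{equation}

\begin{proposition}\label{conn}
Form the graph whose vertices are the irreducible components of all the $\Spec R^\tau$, with $\tau$ tame. Join two of them if their special fibres have a common branch. This graph is connected (or empty).
\end{proposition}

\begin{proof}
We recall the following from \cite{CEGS1,CEGS2}; there is a summary in \cite[\S3]{CEGS3}. The stack $\mathcal C^\tau$ of mod $\varpi$ Breuil--Kisin modules of Barsotti--Tate type, with descent data $\tau$, has dimension $es$. It maps properly onto a stack $\mathcal Z^\tau$ of \'etale $\varphi$-modules. The components of $\mathcal Z^\tau$ have dimension $es$ and are in bijection with the constituents of $\overline{\sigma(\tau)}$. Up to nilpotents, $R^\tau/\varpi$ is a versal ring of $\mathcal Z^\tau$. The pullback of $\mathcal C^\tau$ is the special fibre of a normal, $\OO$-flat, projective $R^\tau$-scheme with generic fibre $\Spec R^\tau[1/p]$. So the components of $R^\tau$ correspond to the connected components of the fibre of $\mathcal C^\tau$ over $\rho_v$. Finally, a deformation that comes from any of the $R^\tau$ is determined by its \'etale $\varphi$-module, independently of $\tau$ \cite[\S2.3]{CEGS1}.

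\emph{Trees.} Let $\bigoplus_{i\in\Z/s\Z}M_i$ be the \'etale $\varphi$-module of $\rho_v(-1)$. Each $M_i$ is a plane over $\Fpbar((y))$; let $\mathcal T_i$ be its Bruhat--Tits tree. Cut every edge into $p$ equal \emph{small edges}; ``vertex'' will still mean a vertex of $\mathcal T_i$. Frobenius gives an embedding $\varphi:\mathcal T_{i-1}\to\mathcal T_i$. It multiplies distances by $p$, takes small edges to edges, and is bijective on the directions at each vertex.

Put $u^{q^2-1}=y$. An inertia-stable $\Fpbar[[u]]$-lattice $\mathfrak M_i$ in $M_i\otimes\Fpbar((u))$ has a basis $u^\alpha f,u^\beta f'$ with $f,f'\in M_i$. It defines the point $x_i$ with coordinate $(\alpha-\beta)/(q^2-1)$ in the apartment of $f,f'$. Inertia acts on $\mathfrak M_i/u$ with exponents $\alpha$ and $\beta$. In a module of Barsotti--Tate type, $\varphi^*\mathfrak M_{i-1}$ is a sublattice of colength $e(q^2-1)$ in $\mathfrak M_i$, and this determines the lattices $\det\mathfrak M_i$. Let $t(x)\in[0,1]$ be the distance from $x$ to the set of even vertices. It follows that the points over $\rho_v$ of all the $\mathcal C^\tau$ together are the tuples $x=(x_i)$ with
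\begin{equation}\label{tree}
d(x_i,\varphi x_{i-1})\le e,\qquad
t(\varphi x_{i-1})=\begin{cases}t(x_i)&e\text{ even,}\\1-t(x_i)&e\text{ odd.}\end{cases}
\end{equation}
The second condition says that the type does not depend on $i$. The type is scalar exactly when one $x_i$, and hence every $x_i$, is a vertex.

Let $\epsilon=(\epsilon_i)$ be a tuple of small edges, and let $E_i$ be the edge containing $\epsilon_i$. Call $\epsilon$ \emph{admissible} if $d(E_i,\varphi\epsilon_{i-1})\le e-1$ for all $i$, the distance being measured between nearest points. The second condition in (\ref{tree}) defines affine contractions $E_i\to\epsilon_{i-1}$, so it has a unique solution $x(\epsilon)\in\prod\epsilon_i$. Suppose that $E_i$ and $\varphi\epsilon_{i-1}$ are distinct and at distance $D$. Then $d(x_i,\varphi x_{i-1})$ is $D+1$ if $D\not\equiv e\pmod 2$. Otherwise it is $D+2\vartheta$, where $\vartheta$ is the distance from $x_i$ to the end of $E_i$ facing $\varphi\epsilon_{i-1}$.

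Hence admissible tuples give solutions of (\ref{tree}), and every solution arises in this way. For a nonscalar type take the small edges containing the $x_i$. For a scalar type let $\epsilon_i$ point from $x_i$ towards $\varphi x_{i-1}$, or in any direction if these coincide. Write $\epsilon\sim\epsilon'$ if $x(\epsilon)$ and $x(\epsilon')$ give the same connected component of the graph. We must show that all admissible tuples are equivalent.

\emph{Rotation.} Suppose that an end of $\epsilon_i$ is a vertex, and that $\epsilon$ stays admissible when $\epsilon_i$ is replaced by any small edge at that vertex. Then all these tuples are equivalent, since they define a map from $\mathbb P^1$ to the fibre of a single $\mathcal C^\tau$.

\emph{Sliding.} Suppose that $\epsilon$ and $\epsilon'$ are admissible and differ only at $i$, where $\epsilon_i$ and $\epsilon_i'$ share an end $b$ which is not a vertex. We show that $\epsilon\sim\epsilon'$.

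A \emph{marking} of a tuple is a choice of ends $a_j$ of $E_j$ and $b_j$ of $\epsilon_j$ such that every $d(a_j,\varphi b_{j-1})$ is at most $e-1$ and has the parity of $e-1$. A tuple has a marking if and only if it is admissible. Since $d(E_{i+1},\varphi b)\le e-1$, our two tuples have a common marking with $b_i=b$.

We can arrange that $a_j\ne b_j$ for all $j$. Run through $j=i+1,\dots,i-1$. Whenever $a_j=b_j$, we may rotate $\epsilon_j$ about this vertex in both tuples. Let $a_{j+1}'$ be the other end of $E_{j+1}$, and rotate so that $\varphi\epsilon_j$ points towards $a'_{j+1}$. (If $a'_{j+1}=\varphi b_j$, then $e$ is even and any direction will do.) Replace $a_{j+1}$ by $a'_{j+1}$, and $b_j$ by the other end of the new $\epsilon_j$. This is again a marking. At the end $a_i\neq b_i$ holds automatically.

Let $\tau$ and $\tau'$ be the types of $x(\epsilon)$ and $x(\epsilon')$. As $p\ge3$, one of $\epsilon_i,\epsilon'_i$ contains no vertex, so we may assume that $\tau$ is not scalar. The two characters of $\tau$ orient the edges $E_j$ at every point of $\mathcal C^\tau$. For cuspidal $\tau$ we take $j$ modulo $2s$ here, the orientation being reversed by $j\mapsto j+s$. Then $\epsilon_j$ is the $(\gamma_j+1)$st small edge of $E_j$, where the $\gamma_j$ are the base $p$ digits of the ratio of the two characters. The parity condition says that exactly one of $a_{j+1}$ and $b_j$ is an initial end. So there are $2^s$ possible shapes of marking, indexed by the sets $J=\{j:b_j\text{ is initial}\}$.

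The points with a marking of shape $J$ form a reduced closed substack $\mathcal C_J$, and these substacks cover $\mathcal C^\tau$. In eigenbases, $\mathcal C_J$ is given by the condition that each Frobenius matrix, after multiplication on both sides by fixed diagonal matrices, is integral in $y$ with determinant of valuation $e-1$. Such matrices form the preimage in the loop group of an affine Schubert variety. So $\mathcal C_J$ is irreducible.

If some $a_j=b_j$, then rotation gives a curve through every point of $\mathcal C_J$ that is contracted in $\mathcal Z^\tau$. So the image of $\mathcal C_J$ is not a component. The condition that $a_j\neq b_j$ for all $j$ reads
$$j-1\notin J,\ j\in J\ \Rightarrow\ \gamma_j\ne0,\qquad j-1\in J,\ j\notin J\ \Rightarrow\ \gamma_j\ne p-1 .$$
These sets $J$ are exactly those that index the constituents of $\overline{\sigma(\tau)}$ \cite[\S2]{CEGS3}. By counting, each of the corresponding $\mathcal C_J$ maps onto a component of $\mathcal Z^\tau$.

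Take the $J$ of our common marking. At every point of $\mathcal C_J$, sliding $\epsilon_i$ across $b_i$ preserves the marking. It moves each $x_j$ inside $E_j$, by rescaling an eigenbasis by fixed powers of $u$. The new lattices do not depend on the eigenbasis, because an Iwahori subgroup fixes its edge pointwise. As $\mathcal C_J$ is reduced, we obtain a morphism $\mathcal C_J\to\mathcal C^{\tau'}$. It preserves \'etale $\varphi$-modules and takes $x(\epsilon)$ to $x(\epsilon')$. Pull $\mathcal C_J$ back to the versal ring, and choose an irreducible component through $x(\epsilon)$. Versal morphisms are flat, so its image is a branch. This branch lies on the components given by both $x(\epsilon)$ and $x(\epsilon')$. Hence $\epsilon\sim\epsilon'$.

\emph{Induction.} Suppose that $\epsilon\not\sim\eta$ are admissible, with $\sum D_i$ minimal, where $D_i$ is the number of steps between small edges needed to go from $\epsilon_i$ to $\eta_i$. If $D_i>0$, let $\epsilon_i'$ be the first step, and let $b_i$ be the common end of $\epsilon_i$ and $\epsilon'_i$. Consider the conditions
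\begin{align*}
(\mathrm A_i)&\quad b_i\text{ is a vertex and }d(b_i,\varphi\epsilon_{i-1})=e,\\
(\mathrm B_i)&\quad d(\varphi b_i,E_{i+1})=e.
\end{align*}
If both fail, then replacing $\epsilon_i$ by $\epsilon'_i$ is a slide or a rotation, contradicting minimality. When $s=1$ a rotation also needs $d(b_i,\varphi b_i)\le e-1$. This holds, for otherwise $E_i$ and $\varphi\epsilon_i$ both lie between $b_i$ and $\varphi b_i$, and $\eta$ is not admissible. So $(\mathrm A_i)$ or $(\mathrm B_i)$ holds whenever $D_i>0$.

Suppose that $(\mathrm A_i)$ holds. The edge containing $\eta_i$ lies beyond $b_i$ as seen from $\varphi\epsilon_{i-1}$. As $\eta$ is admissible, $D_{i-1}>0$ and $\varphi\epsilon'_{i-1}$ is the first edge from $\varphi\epsilon_{i-1}$ towards $b_i$. So $d(b_i,\varphi b_{i-1})=e$ and $(\mathrm B_{i-1})$ fails. Hence $(\mathrm A_{i-1})$ holds, and therefore all $(\mathrm A_j)$ hold. Then the whole tuple $\epsilon'=(\epsilon_j')$ is admissible and $x(\epsilon')=(b_j)=x(\epsilon)$. This contradicts minimality.

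So $(\mathrm B_i)$ holds whenever $D_i>0$. Then $d(E_{i+1},\varphi\eta_i)=e+D_i-1$. The edge containing $\eta_{i+1}$ is therefore at least $D_i$ steps from $E_{i+1}$, and $D_{i+1}\ge p(D_i-1)+1$. Going around $\Z/s\Z$, we find that every $D_i$ is $1$, every $b_i$ is a vertex, and $d(b_{i+1},\varphi\eta_i)=e$. Thus the conditions $(\mathrm A_j)$ hold with $\epsilon$ and $\eta$ exchanged, which we have just excluded.
\end{proof}

\begin{lemma}\label{ord}
Let $\lambda$ lift $\sigma_v=\theta$ or $\sigma_v=\theta\otimes\St$. Suppose that $\bar a\ne0$ and $R^{\lambda,\bar a}\ne0$. Then $R^{\lambda,\bar a}$ is a domain. If $\sigma_v=\theta$, then $T^0$ is nonconstant on every component of its special fibre. If $\sigma_v=\theta\otimes\St$ and $\rho_v$ is not tr\`es ramifi\'ee, then $T^0$ is nonconstant on some component.
\end{lemma}

\begin{proof}
A crystalline lift on which $T_v$ is a unit is an extension of crystalline characters. Their restrictions to inertia and their reductions are determined by $\lambda$ and $\bar a$. Their ratio is $\varepsilon\psi$, where $\psi$ runs through a family of unramified twists parametrized by $\OO[[x]]$. Modulo $\varpi$, the functions $x$ and $T^0-\bar a$ generate the same ideal.

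Let $\mathcal G$ be the projective $R_v^\square$-scheme of lifts with such a filtration, the extension being required to be finite flat after twisting if $\sigma_v=\theta$. In the Steinberg case all such extensions in characteristic zero are crystalline. The closed fibre of $\mathcal G$ is a point or $\mathbb P^1$, so $\mathcal G$ and its special fibre are connected. It is enough to show that $\mathcal G$ is normal and $\OO$-flat, so that it is irreducible and maps onto $\Spec R^{\lambda,\bar a}$, and to examine $x$ on its special fibre.

Up to smooth factors, $\mathcal G$ is formally locally the scheme of cocycles (or finite flat cocycles) with values in $\varepsilon\psi$. This is a vector bundle over $\OO[[x]]$ if $\sigma_v=\theta$, by \cite[Lemma 2.4.2]{Ki}. It is also a vector bundle if $\bar\psi\neq1$, since $H^2$ then vanishes. The lemma is clear in these cases.

Otherwise $\psi$ is ramified and $\bar\psi=1$. By local duality $H^2=\OO[[x]]/(x,\varpi^j)$ for some $j\ge1$ and a suitable choice of $x$. So in suitable linear coordinates the scheme of cocycles is the hypersurface $xy_0+\varpi^jy_1=0$, which is normal and flat. The residual class is peu ramifi\'ee exactly when $\bar y_0=0$. In that case it lies on the component $y_0=0$ of the special fibre, where $x$ is nonconstant.
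\end{proof}

\subsection{Patching}
The next lemma lets us see special fibres of characteristic zero components through Smith theory. Let $C$ be cyclic of order $p$, and assume that $\zeta_p\in\OO$. Let $R'$ be a complete Noetherian local $\OO$-algebra with residue field $k$ and an action of $C$. Let $R$ be its largest quotient with trivial action, and suppose that $\dim R/\varpi\le\delta$. Let $A\subset R'^C$ be an $\OO$-subalgebra over which $R'$ is finite. Suppose that $A$ contains all traces, and that its image in $R/\varpi$ is the ring of $p$th powers. Then $\Spec R/\varpi$ embeds in $\Spec A$.

\begin{lemma}\label{herbrand}
Let $H$ be a finite $R'$-module with a compatible action of $C$. The Tate cohomology groups $\hat H^i(C,H)$ are supported on $\Spec R/\varpi$. Define
$$h(H)=\sum_{\dim\mathfrak p=\delta}\big(\mathrm{length}_{A_{\mathfrak p}}\hat H^0(C,H)_{\mathfrak p}-\mathrm{length}_{A_{\mathfrak p}}\hat H^1(C,H)_{\mathfrak p}\big)[\mathfrak p].$$
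Then $h(H)$ is a rational combination of cycles $[Z/\varpi]$, where the $Z\subset\Spec R$ are closed, integral, $\OO$-flat and of dimension $\delta+1$.
\end{lemma}

\begin{proof}
Traces kill Tate cohomology. If a prime $\mathfrak P\subset R'$ contains all traces, then the $p$ homomorphisms $R'\to R'/\mathfrak P$ obtained from $C$ sum to zero. By independence of characters they coincide, and $p\in\mathfrak P$. This gives the support.

The function $h$ is additive, and it vanishes on induced modules. We use Noetherian induction, and write $\equiv$ for equality modulo rational combinations of the $h(H_1)$, where $H_1$ has smaller support than $H$. We may assume that the annihilator of $H$ is the intersection of one orbit of primes $\mathfrak P_j$. If the orbit is free, then $h(H)\equiv h(\bigoplus H/\mathfrak P_jH)=0$. So let the annihilator be a prime $\mathfrak P$.

If $\varpi\in\mathfrak P$, then $H\otimes\chi=H$ for every character $\chi$ of $C$. If $\varpi\notin\mathfrak P$ and $C$ acts nontrivially on $R'/\mathfrak P$, then this domain has a nonzero eigenvector for every $\chi$. Multiplication by it shows that $h(H\otimes\chi)\equiv h(H)$. In both cases
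$$p\,h(H)\equiv\sum_\chi h(H\otimes\chi)=h(H\otimes\OO[C])=0.$$

In the remaining case $D=R'/\mathfrak P$ is a flat quotient of $R$, and we reduce to $H=D\otimes\chi$. The two Tate groups are $D/p$ and $0$ if $\chi=1$, and they are $0$ and $D/(1-\zeta_p)$ otherwise. Lengths over $A$ and over $R$ differ by the constant $[k(\mathfrak p):k(\mathfrak p)^p]=p^\delta$. So $h(H)$ is a multiple of the $\delta$-dimensional cycle of $D/\varpi$.
\end{proof}

From now on $\rho$ is generic and satisfies the following hypothesis.
\begin{itemize}
\item[(TW)] The restriction $\rho|_{G_{F(\zeta_p)}}$ is irreducible. If $p=5$ and $\sqrt5\in F$, the projective image of $\rho$ is neither $\mathrm{PSL}_2(\F_5)$ nor $\mathrm{PGL}_2(\F_5)$.
\end{itemize}
Fix data without extra operators at the places of $S$ prime to $p$; we suppress them from the notation. If (D) holds, put $F'=F$ and $C=1$. Otherwise take $L_w=\OO$ at these places, and let $F'$ and $C$ be as in \S3.2.

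For a large $r$ and each $N\ge1$, choose a set $Q_N$ of $r$ places outside $S$ with these properties. Each $w\in Q_N$ splits in $F'(\zeta_{p^N})$, the Frobenius eigenvalues of $\rho$ at $w$ are distinct, and $H^1(G_{F,S},\mathrm{ad}^0\rho(1))$ injects into $\bigoplus_{w\in Q_N}H^1(G_w,\mathrm{ad}^0\rho(1))$. This is the usual argument of \cite[Thm.~2.49]{DDT}. It applies because $\rho$ stays irreducible over the $p$-extension $F'(\zeta_{p^N})$ of $F(\zeta_p)$.

Fix a nonprincipal ultrafilter $\mathfrak U$, along which we patch as in \cite{ScholzeLT}. Fix surjections $k_w^\times\to\Z/p^N$ for $w\in Q_N$. We can also arrange that the limiting map $\OO_F^\times\otimes\Z_p\to\Z_p^r$ has finite kernel. Indeed, the elements of $G_{F'(\zeta_{p^\infty})}$ on which $\rho$ has distinct eigenvalues form a nonempty open set, so their Kummer classes span $\mathrm{Hom}(\OO_F^\times,\Q_p)$.

Put $\Delta_N=(\Z/p^N)^{2r}$, $S_\infty=\OO[[\Z_p^{2r}]]$, $B_m=\OO/\varpi^m[\Delta_m]$, and $\delta=2r-2g+1$. Let $Y_N$ be the space with Iwahori level at $Q_N$. Localize its cohomology at $\m$ and at an ordering of the Frobenius eigenvalues at $Q_N$; it then agrees with that of $Y_K$ \cite[Lemma 6.5.8]{ACC}. For a coefficient system $W$ at $p$ put
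$$M^a(W)=\varprojlim_m\,\lim_{\mathfrak U}H^a(Y_N,W\otimes B_m)_\m .$$
For fixed $m$ these groups have bounded order, so the passage to the limit is exact. The $M^a(W)$ are the cohomology of a perfect complex $C_\infty(W)$ over $S_\infty$, or over $S_\infty/\varpi$ if $W$ is killed by $\varpi$. This complex specializes to $R\Gamma(Y_K,W)_\m$ at the augmentation ideal. Let $\T_N$ be the Hecke algebra at level $N$, with $\Delta_N$ adjoined. Then $\T_\infty=\prod_N\T_N$ acts on $M^a(W)$.

Now let $W=\bigotimes_{v|p}W_v$, where each $W_v$ is one of the data of \S4.1: a lift $V_\lambda$ of a weight, with or without $T_v$, or a lattice in $\sigma(\tau)$ or in $\theta\otimes\St$. Let $R'_N$ classify deformations of $\rho|_{G_{F'}}$ unramified outside $S\cup Q_N$, together with values of the extra operators. We impose the corresponding rings of \S4.1 above $p$. Above $Q_N$ we require that the characteristic polynomial of inertia be given by the two diamond characters. Let $\cR'=\varprojlim_a\lim_{\mathfrak U}R'_N/\m^a$, and let $\cR$ be its largest quotient on which $C$ acts trivially. These rings are Noetherian. They are generated by traces and extra operators, so $\cR'$ is a quotient of $\T'_\infty=\prod_N\T_N^{\otimes\#C}$ and $\cR$ is a quotient of $\T_\infty$.

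Let $R_\infty^W$ be the power series ring in $2r+\#S-4g$ variables over the completed tensor product of the normalized rings of \S4.1, for $v|p$, and the unrestricted normalized lifting rings at the other places of $S$. It is $\OO$-flat, of relative dimension $\delta+j$ with $j=4\#S-1$. There is a finite map
\begin{equation}\label{finite}
R_\infty^W\longrightarrow\cR[[y_1,\dots,y_j]],
\end{equation}
where the $y_i$ are framing variables. To construct it, note that by Schur's lemma a $C$-invariant normalized deformation extends uniquely to a normalized deformation of $\rho$. By the choice of $Q_N$, the framed normalized deformation ring needs $r+\#S-1-3g$ generators over the local rings. Use the other $r-g+1$ variables for the determinant on a subgroup of $\Z_p^r$ which is complementary to the units up to finite index. Class field theory then gives finiteness. We make these choices without any condition at $p$, so that they do not depend on $W$.

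A cycle on $\Spec\cR$ can be pulled back to $\cR[[y_1,\dots,y_j]]$ and pushed forward along (\ref{finite}). Put $\bar W=W/\varpi$. Let $z(\bar W)$ be the cycle obtained in this way from the $\delta$-dimensional cycle $\sum_a(-1)^a[M^a(\bar W)]$. This makes sense by the next proposition.

\begin{proposition}\label{cycles}
Each $M^a(\bar W)$ is supported on $\Spec\cR/\varpi$, which has dimension at most $\delta$. The cycle $z(\bar W)$ is a rational combination of the special fibres of the irreducible components of $\Spec R_\infty^W$.
\end{proposition}

\begin{proof}
The bound on the dimension follows from (\ref{finite}). Let $M'^b$ be the patched cohomology groups over $F'$, with coefficients $W^{\boxtimes\#C}$. Apply Proposition \ref{lgc} over $F'$, with $S$ enlarged by the primes below $Q_N$; the number of places is bounded independently of $N$. It shows that the kernel $I$ of $\T'_\infty\to\cR'$ acts nilpotently on $M'^b$, and likewise with coefficients modulo $\varpi$.

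If $C=1$, this gives the support. Moreover $z(\bar W)$ is then the special fibre of the cycle $\tilde z(W)$ on $\Spec R^W_\infty$ obtained from the $(\delta+1)$-dimensional cycle $\sum(-1)^a[M^a(W)]$. This proves the proposition in that case.

Suppose that $C\ne1$. Let $R'$ be the quotient of $\cR'$ that acts faithfully on the $I$-adic graded pieces of these modules. Let $A$ be the image in $R'$ of $(\T'_\infty)^C$. The ring $R'$ is finite over the $C$-invariants of $S_\infty^{\hat\otimes p}$, hence over $A$. Modulo traces and $\varpi$, the map $\nu$ identifies $\T_\infty/\varpi$ with $(\T'_\infty)^C$, and $\nu(t)$ maps to $t^p$ in $\cR/\varpi$. So Lemma \ref{herbrand} applies to the graded pieces, and by additivity to the $M'^b$. Under this identification the two embeddings of $\Spec R/\varpi$ in $\Spec\T_\infty$ agree.

Patch the spectral sequence of Lemma \ref{smith} and the spectral sequence (\ref{ss2}), in large total degree. With $V=\bar W\otimes B_m$ the first one degenerates. So each $M^a(\bar W)$ is a subquotient of the abutment, which is supported on $\Spec\cR/\varpi$ by (\ref{ss2}) and Lemma \ref{herbrand}.

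Now take $V=W\otimes B_m$. For $b>0$, the limit $\varprojlim_mH^b(C,\OO/\varpi^m)$ is $\OO/p$ if $b$ is even and $0$ if $b$ is odd. Both spectral sequences have period two in large degree. Comparing the difference of two consecutive degrees gives
$$\mathrm{length}(\OO/p)\sum_a(-1)^a[M^a(\bar W)]=\sum_b(-1)^bh(M'^b).$$
We conclude by Lemma \ref{herbrand}. Indeed, finite pushforward commutes with taking special fibres, and it sends a flat integral subscheme of dimension $\delta+j+1$ to a multiple of a component of $\Spec R^W_\infty$.
\end{proof}

\begin{theorem}\label{converse}
Let $F$ be an imaginary CM field and $p$ an odd prime. Let $\rho:G_F\to\GL_2(\Fpbar)$ be generic and satisfy {\rm(TW)}. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] For some $\sigma\in W(\rho)$ and all levels $K$ maximal at $p$, we have $H^i(Y_K,\sigma)_\m=0$ unless $g\le i\le3g-1$.
\item[(b)] Condition {\rm(D)} holds, $\zeta_p\notin F$, and $\rho$ comes from a cuspidal automorphic representation $\pi$ of $\GL_2(\A_F)$ of weight two whose inertial type at every finite place has order prime to $p$.
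\end{enumerate}
Then $W(\rho)=W^?(\rho)$.
\end{theorem}

In (b), weight two means cohomological for the trivial coefficient system. The inertial type is the action of inertia on the Weil--Deligne representation, with the monodromy forgotten.

\begin{proof}
Every weight $\sigma$ is of the form $\bar W$, so $z(\sigma)$ is defined, and $z$ is additive in exact sequences. Call $\sigma$ \emph{essential} if $z(\sigma)\neq0$ when $T_v$ is adjoined at exactly those $v$ where $\sigma_v$ is a twist of $\St$, for some choice of residual values. Essential weights are modular. If $z(\sigma)\neq0$ with no $T_v$ adjoined, then $\sigma$ is essential, since forgetting the $T_v$ is a pushforward of cycles.

\emph{Some weight is essential.} We use \cite[Lemma 6.2]{CG}: if a nonzero perfect complex of amplitude $l_0$ over a regular local ring has support of codimension at least $l_0$, then its cohomology lies in the top degree and has codimension exactly $l_0$. Here $l_0=2g-1$.

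In case (a), take a level at which $\sigma$ occurs. The lemma applies to $C_\infty(\sigma)$ by Proposition \ref{cycles}, and gives $z(\sigma)\neq0$.

In case (b) we have $F'=F$. At each $w\in S$ let $(K_w,L_w^\vee)$ be a type contained in $\pi_w$. At $v|p$ we take $L_v$ to be a lattice in $\sigma(\tau)$, or in $\theta\otimes\St$ if $\pi_v$ is special. For neatness, use the pro-unipotent Iwahori subgroup at one further unramified place $w$ with large residue characteristic and $\#k_w\not\equiv1\pmod p$. The points of that datum are unipotently ramified.

By Proposition \ref{lgc}, $\tilde z(W)$ involves only components with these fixed inertial types. The special fibres of two such components have no common component. Above $p$ this follows from (L1) and (L2). Away from $p$, the ring of a nonscalar type of order prime to $p$ is formally smooth, and the unramified and Steinberg components of a scalar type are computed in \cite[\S5]{Sho}. So it is enough to show that $\tilde z(W)\neq0$. For then $z(\bar W)\ne0$, and $z(\sigma)\neq0$ for some constituent $\sigma$ of $\bar W$.

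The representation $\pi$ gives a point of $\Spec\cR[1/p]$ above the augmentation ideal. The fibre of $C_\infty(W)$ there is nonzero and lies in degrees $g,\dots,3g-1$ \cite[Thm.~2.4.10]{ACC}. So near this point $C_\infty(W)$ has cohomology in degree $3g-1$ only, and its support has dimension $\delta+1$. The other points of the support with the same image under (\ref{finite}) are twists of $\pi$ by characters of finite $p$-power order, unramified outside the $Q_N$. Twisting by such a character is an automorphism of the patched system, so the same holds at those points. Hence there is no cancellation, and $\tilde z(W)\ne0$.

\emph{Changing the weight at one place.} Let $\sigma_v\otimes\sigma^v$ be essential. We show that $\sigma'_v\otimes\sigma^v$ is essential for every $\sigma_v'\in W^?_v(\rho)$; together with Theorem \ref{main} this finishes the proof. We omit $\sigma^v$ from the notation. By Theorem \ref{main} and (L2) we may assume that $\rho_v$ is not tr\`es ramifi\'ee.

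First, $\theta$ is essential if and only if $\theta\otimes\St$ is. Write $z_{\bar a}$ for the cycle with $T_v$ adjoined and localized at $\bar a$. By (L1), the Barsotti--Tate ring is regular at the generic points of its special fibre, so adjoining $T_v$ does not change it there. Hence $z(\theta)\ne0$ if and only if some $z_{\bar a}(\theta)\ne0$.

There are Hecke operators in both directions between the weights $\theta$ and $\theta\otimes\St$. They commute with $T_v$, and both composites are $S_v-T_v^2$, where $S_v$ is the central operator of $\varpi_v$. Explicitly, for $\theta=1$ they are the off-diagonal entries of $\left(\begin{smallmatrix}0&1\\ \varpi_v&0\end{smallmatrix}\right)$ acting at Iwahori level, with respect to the decomposition $\mathrm{Ind}\,1=1\oplus\St$. The diagonal entries are $T_v$ and $-T_v$ (see \cite{BL}). On the support, $S_v$ is a nonzero constant times $\mu(\gamma_v)^2$. So $z_{\bar a}(\theta\otimes\St)-z_{\bar a}(\theta)$ is zero if $\bar a=0$, and otherwise it is supported where $T^0$ is constant.

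For $\bar a\ne0$, Proposition \ref{cycles} and Lemma \ref{ord} show that each of the two cycles is the product of the special fibre of its ring $R^{\lambda,\bar a}$ with a cycle in the remaining factors. By Lemma \ref{ord} again, each of them is either zero or has a component on which $T^0$ is nonconstant. So they vanish together, as claimed.

In particular some non-Steinberg weight at $v$ is essential. For non-Steinberg $\sigma'_v$, Proposition \ref{cycles} and (L1) let us write
$$z(\sigma_v')=\sum_b\,[b]\times m(b),$$
where $b$ runs over the branches of $\sigma'_v$ and $m(b)$ is a cycle in the remaining factors. Apply Proposition \ref{cycles} with $W_v$ a lattice in $\sigma(\tau)$. The reduction of $\sigma(\tau)$ is multiplicity free, and each of its branches lies on exactly one component of $R^\tau$, with multiplicity one. So $m$ is constant on the branches of each component. By Proposition \ref{conn} it is constant on all branches, and it is not zero. Thus every non-Steinberg weight in $W^?_v(\rho)$ is essential. The Steinberg weights in $W_v^?(\rho)$ are then essential by (\ref{sttriv}).
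\end{proof}

\begin{remark}
We have not proved Conjecture \ref{conj} in full. The converse is not treated when $p=2$ or when (TW) fails, and both directions assume genericity. Condition (a) is expected always to hold \cite{CG}, but we do not prove it when $g>1$. Conditions (a) and (b) are used only to produce one essential weight.
\end{remark}

\section{Examples}
\subsection{Imaginary quadratic fields}
\begin{lemma}
If $F$ is imaginary quadratic, then every irreducible $\rho:G_F\to\GL_2(\Fpbar)$ is generic.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the image of $G_{F(\zeta_p)}$ in $\mathrm{PGL}_2\times\mathrm{PGL}_2$ under $(\rho,\rho^c)$. The restriction of $\rho$ to $G_{F(\zeta_p)}$ is semisimple and not scalar, so neither projection of $\Gamma$ is a $p$-group. For $i=1,2$ choose $\gamma_i\in\Gamma$ of order prime to $p$ with nontrivial $i$th coordinate. One of $\gamma_1$, $\gamma_2$, $\gamma_1\gamma_2$ has both coordinates nontrivial and of order prime to $p$. A prime $\ell\equiv1\pmod p$, split in $F$ and with this Frobenius, has the required property.
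\end{proof}

So for Bianchi modular forms the inclusion $W(\rho)\subset W^?(\rho)$ holds for every prime $p$ and every irreducible $\rho$. Condition (a) is also automatic for modular $\rho$, since $Y_K$ is an open $3$-manifold and $H^0$ is Eisenstein. Thus Conjecture \ref{conj} holds for all odd $p$ under (TW).

\subsection{Elliptic curves}
The inertial types of an elliptic curve have order dividing $24$. Suppose that $p\ge5$, that $\zeta_p\notin F$, and that (D) holds. Then Theorem \ref{converse}(b) determines the weights of $E[p]$ for every modular elliptic curve $E/F$ such that $E[p]$ is generic and satisfies (TW). If $F^+/\Q$ is Galois, condition (D) says only that $F^+$ has more than one prime above $p$.

For instance, take $F=\Q(\sqrt{-5},\sqrt{11})$ and $p=5$. There are two places above $5$, each with $e=2$ and residue field $\F_5$, and both ramify in $F/F^+$. Let $E/\Q$ have conductor $14$. It is supersingular at $5$, and its mod $5$ image contains $\mathrm{SL}_2(\F_5)$. So $\rho=E[5]|_{G_F}$ is generic and satisfies (TW) and (b). At both places $\rho|_{I_v}\simeq\psi^2\oplus\psi^{10}$, where $\psi$ is a fundamental character of level two. Solving (\ref{schein}) gives
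$$W_v^?(\rho)=\{\,1,\ \mathrm{Sym}^4,\ \det\otimes\,\mathrm{Sym}^2,\ \det\nolimits^3\otimes\,\mathrm{Sym}^2\,\}.$$
Hence $\rho$ is modular of exactly the sixteen tensor products of these weights.

\end{document}
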